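# The 600-Cell Maximizes Surface Area among Inscribed Polytopes with 120 Vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among all convex polytopes with at most 120 vertices in the four-dimensional unit ball, the regular 600-cell is the only one with largest surface area. This is an equality case of a simplex bound that extends an inequality of L. Fejes Tóth to higher dimensions. We also establish this bound in every dimension $d\ge4$ for $C^d$ or more vertices, with $C$ an absolute constant. Neither result restricts the positions of the circumcenters of the faces.

## 1 Introduction

A convex polytope in $\mathbb R^d$ is *inscribed* if its vertices lie on the unit sphere. Suppose it has $m$ vertices and contains the origin in its interior, and triangulate its boundary without adding vertices. Every $(d-1)$-simplex $T$ of this triangulation projects radially to a spherical simplex. We write $\operatorname{area}(T)$ for the $(d-1)$-dimensional volume of $T$, $\operatorname{sph}(T)$ for that of its projection, and $\operatorname{ang}(T)$ for the sum of the solid angles at the vertices of the projection. With $\sigma_k$ the measure of the unit $k$-sphere, we have

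$$\sum\nolimits_T\operatorname{sph}(T)=\sigma_{d-1},\qquad \sum\nolimits_T\operatorname{ang}(T)=m\,\sigma_{d-2}.\tag{1}$$

Let $\Delta_s$ be the regular $(d-1)$-simplex with vertices on the unit sphere and squared circumradius $s\in(0,1)$. If copies of $\Delta_s$ could be assembled into a polytope, its numbers of facets and vertices would be

$$f(s)=\frac{\sigma_{d-1}}{\operatorname{sph}(\Delta_s)},\qquad m(s)=\frac{f(s)\operatorname{ang}(\Delta_s)}{\sigma_{d-2}}.$$

We say that the *simplex bound* holds for $s$ if every convex $d$-polytope with at most $m(s)$ vertices in the unit ball has surface area at most $f(s)\operatorname{area}(\Delta_s)$.

In $\mathbb R^3$, this inequality goes back to Fejes Tóth [6, 7], and it is sharp for the regular tetrahedron, octahedron and icosahedron. His proof assumes the *foot condition*, which requires each face to contain its circumcenter. Linhart [12] later removed this assumption; see [4] for the history and for the case of five vertices. The search for similar extremal properties of the regular polytopes in higher dimensions also goes back to Fejes Tóth [7]. For surface area, Tanner [13] settled the case of $d+1$ vertices (see also [9]), and the order of best approximation by many vertices is studied in [10]. We know of no simplex bound for $d\ge4$ in the literature beyond Tanner's case. The 600-cell is an optimal packing of caps [1] and a universal energy minimizer [2], but these properties concern pairwise distances and do not control the areas of facets. For the related problem of largest volume, see [11].

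In this paper, we prove the simplex bound for the 600-cell and, in all dimensions, for every $s$ below an absolute constant; see the 600-Cell Theorem and the Simplex Bound Theorem in Section 3. The obstacle is that the natural inequality for a single simplex can fail if its circumcenter lies outside. We decompose each simplex into signed cones from its circumcenter and move surplus between neighbors. Two earlier techniques enter. The cancellation of signed cones on the two sides of a Delaunay face appears in [5, 8]. The counting of vertices by angles and the symmetrization of the angle integral are due to Coxeter, Few and Rogers [3]. What combines them here is an identity that evaluates the cones at an auxiliary radius and leaves a remainder that is convex in the squared edge lengths.

**Outline.** Section 2 introduces a functional on ridges and proves the identity. Section 3 derives the simplex bound from three conditions that involve only regular simplices. Section 4 verifies these conditions. Section 5 lists what remains open.

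## 2 The Ridge Functional

We express volume and angle sum as Gaussian integrals and then move them one dimension down. Throughout, $d\ge4$ and $n=d-1$. All simplices have linearly independent vertices on the unit sphere. We call a simplex a *facet* if it has $d$ vertices and a *ridge* if it has $n$ vertices. For $t\in(0,1)$ we write $h=\sqrt{1-t}$, and similarly $h_0=\sqrt{1-t_0}$ and $h_*=\sqrt{1-s}$.

**Facets.** Given $\alpha,\beta>0$, the *score* of a facet is

$$N(T)=\frac{\alpha\operatorname{sph}(T)+\beta\operatorname{ang}(T)}{\operatorname{area}(T)} .$$

By (1), the simplex bound would follow from $N(T)\ge N(\Delta_s)$ for all $T$. No choice of weights achieves this. For example, take a small convex quadrangle on a great 2-sphere in $\mathbb R^4$ whose vertices are not on a circle. They span a tetrahedron of positive volume with flat projection, so nearby facets have scores close to $0$.

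For a simplex $\Sigma$ with vertices $v_1,\dots,v_k$ and for $b\in[0,\infty)^k$, set

$$\xi=\sum_j b_jv_j,\quad S=\sum_jb_j,\quad L_i=S-\langle\xi,v_i\rangle,\quad W_i=\|\xi\|^2-\langle\xi,v_i\rangle^2 .$$

With $C_k=\int_0^\infty\nu^{k-1}e^{-\nu^2/2}\,d\nu$, we define integrals over the orthant and over its walls:

$$X_\Sigma[\phi]=\frac{n!}{C_d}\int e^{-\|\xi\|^2/2}\phi(S)\,db,\qquad Y_\Sigma[\phi]=\frac{n!}{C_n}\sum_i\int_{b_i=0}e^{-W_i/2}\phi(L_i)\,db .$$

A facet $T$ with squared circumradius $t$ spans a hyperplane at distance $h$ from the origin. The determinant of its vertices is $\pm n!\,h\operatorname{area}(T)$, and so is the determinant of the projections of the $v_j$, $j\neq i$, to $v_i^\perp$. Computing the Gaussian measure of the cones they span gives

$$\operatorname{sph}(T)=h\operatorname{area}(T)\,X_T[1],\qquad \operatorname{ang}(T)=h\operatorname{area}(T)\,Y_T[1].\tag{2}$$

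**Ridges.** Let $\psi(x)=\int_0^\infty e^{-\nu^2/2-\nu x}\,d\nu$ and $\chi=-\psi'$. Integration by parts gives $x\psi(x)=1-\chi(x)$. Write $\psi_z(x)=\psi(zx)$ and $\chi_z(x)=\chi(zx)$. The *ridge functional* of $F$ at the parameter $t$ is $U_F(t)=P_F(t)+Q_F(t)$, where

$$P_F(t)=\alpha X_F[\psi_h],\qquad Q_F(t)=\frac{\beta}{\sqrt t}\,Y_F[\psi_{h/\sqrt t}] .$$

For a facet, we will also need

$$G_T(t)=\alpha X_T[\chi_h]+\frac\beta t\,Y_T[\chi_{h/\sqrt t}] .$$

In these definitions, $t$ is free and need not be related to the circumradius.

**Circumcenter Lemma.** *Let $T$ be a facet with squared circumradius $t$, let $\lambda_1,\dots,\lambda_d$ be the barycentric coordinates of its circumcenter, and let $F_i$ be the ridge opposite $v_i$. For every $t_0\in(0,1)$,*

$$hN(T)=h_0\sum_i\lambda_iU_{F_i}(t_0)+(t_0-t)\,G_T(t_0).\tag{3}$$

*Proof.* The circumcenter $\sum_j\lambda_jv_j$ has scalar product $h^2$ with every vertex. Hence the derivatives of $S$ and $\|\xi\|^2/2$ in the direction $\lambda$ are $1$ and $h^2S$. The derivatives of $L_i$ and $W_i/2$ in the direction $(\lambda_j)_{j\ne i}$ are $t$ and $h^2L_i$. Applying the divergence theorem to these constant vector fields, we get

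$$\sum_j\lambda_jX_{F_j}[\phi]=X_T[h^2x\phi-\phi'],\qquad\sum_j\lambda_jY_{F_j}[\phi]=Y_T[h^2x\phi-t\phi'],$$

where $x$ is the argument of $\phi$. Take $\phi=z\psi_z$, so that $x\phi=1-\chi_z$ and $\phi'=-z^2\chi_z$. With $z=h_0$, the first bracket on the right is $h^2-(t_0-t)\chi_z$. With $z=h_0/\sqrt{t_0}$, the second is $h^2-(t_0-t)\chi_z/t_0$. Adding the equations with weights $\alpha$ and $\beta$ and using (2) gives the claim. ∎

**Symmetrization.** Write $\ell_{ij}=1-\langle v_i,v_j\rangle$ for half the squared length of an edge, and $\ell$ for the average of the $\ell_{ij}$ over all edges of a simplex. We call $\tau=\frac nd\ell$ the *size* of the simplex, so that $\Delta_\tau$ and its ridges have size $\tau$. Set $r=1-1/n^2$, and write $t_T$ and $\rho_F$ for the squared circumradii of a facet and a ridge.

The barycenter of a simplex with $k$ vertices has squared norm $1-\frac{k-1}k\ell$, and it is no closer to the origin than the circumcenter. This gives the two inequalities in

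$$\tau_T\le t_T,\qquad r\tau_F\le\rho_F,\qquad\sum_i\lambda_i\tau_{F_i}=\frac{d\,\tau_T-2t_T}{n-1}.\tag{4}$$

The equation follows from $\binom n2\ell_{F_i}=\binom d2\ell_T-\sum_j\ell_{ij}$ and $\sum_i\lambda_i\ell_{ij}=t_T$.

**Symmetrization Lemma.** *Fix $t$. Each of $P_F(t)$, $P_F'(t)$, $Q_F(t)$ and $G_T(t)$ is at least its value for the regular simplex of the same size, and this value is a convex function of the size. For $G_T(t)$, equality holds only if $T$ is regular.*

*Proof.* As functions of the $\ell_{ij}$, both $\|\xi\|^2$ and $L_i$ are affine, and $W_i$ is concave. Furthermore, $\psi$ and $\chi$ are positive mixtures of exponentials. Each of the four quantities is therefore a positive mixture of exponentials of convex functions, and thus convex. It is invariant under relabeling the vertices, and the average of the Gram matrix over all relabelings is the Gram matrix of the regular simplex of the same size. Jensen's inequality gives the bound. Finally, $X_T[\chi_h]$ is strictly convex because the products $b_ib_j$ are linearly independent. ∎

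**Regular case.** We write $P(\tau,t)$, $Q(\tau,t)$, $U(\tau,t)$, $G(\tau,t)$ for the values at regular simplices of size $\tau$, with subscripts $\tau$ and $t$ for partial derivatives. By (3), $N(\Delta_\tau)=U(\tau,\tau)$.

To get explicit formulas, let $\eta$ be uniformly distributed in the standard simplex with $k$ coordinates. Let $B\in[0,1]$ be independent of $\eta$, with $\Pr[B>x]=(1-x)^{k/2}$. We write $\mathbb E_k$ for the expectation, noting that $\mathbb E_k\|\eta\|^2=\frac2{k+1}$ and $\mathbb E_kB=\frac2{k+2}$. The substitution $1-B=p/(p+2z\nu+\nu^2)$ shows that for $p,z>0$,

$$I_k(p,z):=k\int_0^\infty\frac{d\nu}{(p+2z\nu+\nu^2)^{(k+1)/2}}=p^{-\frac{k-1}2}\,\mathbb E_k\big[(Bp+(1-B)z^2)^{-1/2}\big].$$

Now set $p=1-\ell+\ell\|\eta\|^2$ and $w=1-\ell+\|\eta\|^2$. At $b=\eta$, we have $\|\xi\|^2=p$ in the integral $X_F$, and $W_i=\ell w$, $L_i=\ell$ in the integral $Y_F$. Substituting $b=S\eta$, replacing $\nu$ by $S\nu$, and integrating over $S$, we get $P=\alpha\,\mathbb E_nI_n(p,h)$ and $Q=\beta n^2t^{-1/2}\,\mathbb E_{n-1}I_{n-1}(\ell w,\ell h/\sqrt t)$. That is,

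$$P=\alpha\,\mathbb E_n\Big[p^{-\frac{n-1}2}\big(Bp+(1-B)h^2\big)^{-1/2}\Big],\tag{5}$$

$$Q=\beta n^2\ell^{-\frac{n-1}2}\,\mathbb E_{n-1}\Big[w^{-\frac{n-2}2}\big(Bwt+(1-B)\ell h^2\big)^{-1/2}\Big].\tag{6}$$

## 3 Optimality

We show that the area-weighted average score is at least the score of $\Delta_s$, provided the regular ridge functional satisfies three conditions. In this section, the facets and ridges are those of a triangulated boundary as in Section 1.

**Cancellation.** Let $F=F_i$ be a ridge of $T$. Let $z$ be the signed distance of the circumcenter of $T$ from the affine hull of $F$, positive on the side of $T$. Then

$$t_T=\rho_F+z^2,\qquad z\operatorname{vol}_{n-1}(F)=n\lambda_i\operatorname{area}(T).$$

Let $z'$ be the same distance for the other facet, $T'$, that contains $F$. Projected along $F$ to a plane, the two facets become segments that start at the circumcenter $c_F$ of $F$. They lie on opposite sides of the direction from $c_F$ to the origin and form angles $\vartheta$ and $\vartheta'$ with it. Convexity gives $\vartheta+\vartheta'\le\pi$. Since $z=\|c_F\|\cos\vartheta$ and $z'=\|c_F\|\cos\vartheta'$, we have $z+z'\ge0$, with equality iff $T$ and $T'$ span the same hyperplane.

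It follows that $\Psi(z)+\Psi(z')\ge0$ for every odd non-decreasing function $\Psi$. Summing over the ridges, we obtain:

**Cancellation Lemma.** *For each ridge $F$, let $\Gamma_F$ be a function on $[\rho_F,1)$ such that $\Psi_F(z)=z\,\Gamma_F(\rho_F+z^2)$ is non-decreasing. Then*

$$\sum_T\operatorname{area}(T)\sum_i\lambda_i\Gamma_{F_i}(t_T)=\frac1n\sum_F\operatorname{vol}_{n-1}(F)\,\big[\Psi_F(z)+\Psi_F(z')\big]\ \ge\ 0 .$$

**Admissible radii.** We call $s$ *admissible* if there are $\alpha,\beta>0$ and $t_0\in(s,1)$ with the following properties.

- **[A]** The function $\tau\mapsto U(\tau,\tau)$ has value $1$ and derivative $0$ at $\tau=s$.
- **[B]** The tangent line $\Lambda(\tau)=U(s,t_0)+U_\tau(s,t_0)(\tau-s)$ satisfies
$$\Lambda(\tau)>\frac12\Big(\frac{h_*}{h_0}+\frac{h_0}{h_*}\Big)\qquad\text{for }-\frac{2t_0}{n-1}\le\tau\le\frac{t_0}r .$$
- **[C]** Whenever $t_0\le t<1$ and $0<r\tau\le\rho\le t$, we have
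$$P(\tau,t)+2(t-\rho)P_t(\tau,t)+\frac\rho t\,Q(\tau,t)>1 .$$

**Transfer Lemma.** *The simplex bound holds for every admissible $s$. If an inscribed polytope with the origin in its interior attains it, then all facets of its triangulated boundary are congruent to $\Delta_s$.*

*Proof.* Consider first an inscribed polytope with the origin in its interior. We define

$$\Gamma_F(t)=\begin{cases}\dfrac{h_0}{h}\,\big[U_F(t_0)-\Lambda(\tau_F)\big]&\text{if }t\le t_0,\\[2mm] U_F(t)-1&\text{if }t>t_0,\end{cases}$$

and check that $\Psi_F$ is non-decreasing. Since $\Psi_F$ is odd, we may assume $z\ge0$. While $t=\rho_F+z^2\le t_0$, the factor $z/h$ increases, and the bracket is a non-negative constant by the Symmetrization Lemma. If $t$ passes through $t_0$, then $\tau_F\le t_0/r$ by (4), so the jump $z[\Lambda(\tau_F)-1]$ is non-negative by [B]. For $t>t_0$, we note that $\sqrt t\,Q_F(t)$ increases with $t$ because $\psi$ decreases, and that $z/\sqrt t$ has derivative $\rho_Ft^{-3/2}$ with respect to $z$. Hence

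$$\Psi_F'(z)\ge P_F(t)+2(t-\rho_F)P_F'(t)+\frac{\rho_F}t\,Q_F(t)-1>0,\tag{7}$$

where the last step uses the Symmetrization Lemma, (4) and [C].

Next we show that every facet satisfies

$$N(T)-1\ \ge\ \sum_i\lambda_i\Gamma_{F_i}(t_T).\tag{8}$$

Write $t=t_T$ and $\tau=\tau_T$. If $t>t_0$, then (8) holds with equality, by the Circumcenter Lemma with $t$ in place of $t_0$. Suppose therefore that $\tau\le t\le t_0$, and set $\bar\tau=(d\tau-2t)/(n-1)$. By (3) and (4), $h$ times the difference between the two sides of (8) is

$$(t_0-t)\,G_T(t_0)+h_0\Lambda(\bar\tau)-h .$$

Let $\tilde G$ be the tangent line of $G(\cdot,t_0)$ at $s$. By the Symmetrization Lemma and $2hh_*\le h_*^2+h^2$, this expression is at least

$$E(\tau,t)=(t_0-t)\,\tilde G(\tau)+h_0\Lambda(\bar\tau)-\frac{h_*^2+1-t}{2h_*}.$$

We examine $E$ on two sides of the triangle $0\le\tau\le t\le t_0$. On the side $t=t_0$, we have $-2t_0/(n-1)\le\bar\tau\le t_0$, so $E>0$ by [B]. On the side $t=\tau$, the function $E$ is a quadratic polynomial. By (3) applied to $\Delta_\tau$, it agrees to first order at $s$ with $\sqrt{1-\tau}\,[N(\Delta_\tau)-1]$. Thus [A] implies $E(\tau,\tau)=g(\tau-s)^2$ for some constant $g$, and $g>0$ because $E(t_0,t_0)>0$. For fixed $\tau$, the function $E$ is affine in $t$. It is therefore non-negative on the triangle and vanishes only at $\tau=t=s$. This proves (8). It also shows that for $t\le t_0$, equality requires $T$ to be congruent to $\Delta_s$.

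Multiply (8) by $\operatorname{area}(T)$ and add. The Cancellation Lemma, (1) and $N(\Delta_s)=1$ give

$$\sum_T\operatorname{area}(T)\le\alpha\sigma_{d-1}+\beta\,m(s)\,\sigma_{d-2}=f(s)\operatorname{area}(\Delta_s).$$

If some facet has $t_T>t_0$, then so do all facets in the same hyperplane. One of them has a ridge with $z+z'>0$, and by (7) this ridge makes the inequality strict. This proves the statement about equality.

Finally, take any $d$-polytope in the unit ball. If the origin is an interior point, then pushing the vertices radially to the sphere enlarges the polytope. Otherwise, translate it so that the center of its smallest enclosing ball is the origin. It now contains the origin, so it is a limit of similar polytopes in the unit ball that contain the origin in their interiors. The bound follows from the monotonicity and continuity of surface area. ∎

**Optimality of the 600-cell.** The facets of the inscribed regular 600-cell are copies of $\Delta_s$ with $d=4$ and $s=\frac34(1-\cos\frac\pi5)$. Here $f(s)=600$ and $m(s)=120$.

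**600-Cell Theorem.** *A convex $4$-polytope with at most $120$ vertices in the unit ball has surface area at most $50\sqrt2\,(\sqrt5-2)=16.69\ldots$, with equality only for the inscribed regular $600$-cell.*

*Proof.* Section 4.1 shows that $s$ is admissible, which gives the bound. Consider a polytope that attains it. A half-ball has surface area $\pi^2+4\pi/3<15$, so the origin is an interior point. Surface area is strictly monotone under inclusion, so the polytope is inscribed. By the Transfer Lemma, its boundary projects to a face-to-face tiling of the sphere by regular tetrahedra of edge length $\pi/5$. Adjacent tiles are mirror images of each other, so one tile determines the tiling. It is therefore the tiling defined by the 600-cell. ∎

**Simplex Bound Theorem.** *There are absolute constants $s_0>0$ and $C$ such that the simplex bound holds for all $d\ge4$ and $0<s\le s_0$. Every number of vertices $m\ge C^d$ equals $m(s)$ for some such $s$.*

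*Proof.* Section 4.2 shows that all $s$ up to an absolute constant $s_0\le\frac12$ are admissible. For $T=\Delta_s$, integration over $S$ gives $X_T[1]=\mathbb E_d[p^{-d/2}]\ge1$ and $Y_T[1]=nd\,\mathbb E_n[(\ell w)^{-n/2}]$. Since $\sigma_{d-1}\le2\sigma_{d-2}$, equation (2) implies $m(s)\le2nd\,[\ell(1-\ell)]^{-n/2}$. Thus $m(s_0)\le C^d$. The function $m(s)$ is continuous and tends to infinity as $s\to0$, so it takes every larger value. ∎

## 4 Admissibility

It remains to verify [A], [B] and [C] in the two cases used above. The left side of [C] is affine in $\rho$, so we only need to consider $\rho=r\tau$ and $\rho=t$.

### 4.1 The 600-Cell

Here $n=3$, and we use $\ell=\frac43\tau$ as the variable, so that $r\tau=\frac23\ell$. The 600-cell has $\ell_*=1-\cos\frac\pi5=0.190983\ldots$. We choose $t_0=0.21$.

**The weights.** Let $\theta$ be the dihedral angle of the projection of $\Delta_\tau$. Then $\cos\theta=(1-\ell)/(3-2\ell)$, the area is $\ell^{3/2}/3$, and the angle sum is $12\theta-4\pi$. At $\ell_*$, we have $\theta=2\pi/5$, and the spherical volume is $\pi^2/300$. By Schläfli's formula, its derivative with respect to $\theta$ is half the total spherical edge length, which is $3\pi/5$. Condition [A] thus reads

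$$\frac{\pi^2}{300}\,\alpha+\frac{4\pi}5\,\beta=\frac{\ell_*^{3/2}}3,\qquad\frac{3\pi}5\,\alpha+12\beta=\frac{\sqrt{\ell_*}}2\,(3-2\ell_*)^2\sin\frac{2\pi}5 .$$

The solution is $\alpha=0.74747\ldots$ and $12\beta=0.015422\ldots$, and both are positive.

**The two summands.** Expanding $P=\alpha\,\mathbb E_3I_3(p,h)$ in powers of $\ell$ and $t$ gives

$$P=\alpha\sum_{j\ge0}a_j(t)\,\mu_j\,\ell^j,\qquad a_j(t)=3(j+1)\sum_{i\ge0}\binom{2i}i\frac{(t/4)^i}{2i+2j+3},$$

where $\mu_j=\mathbb E_3(1-\|\eta\|^2)^j$. We have $\mu_1=\frac12$, $\mu_2=\frac4{15}$, $\mu_{j+1}\le\frac23\mu_j$, and $a_j\le3/(2h)$. At $t_0$, the series give

$$a_0=1.07122\ldots,\quad a_1=1.30289\ldots,\quad a_2=1.40663\ldots,\quad a_0'>0.384,\quad a_1'>0.56 .$$

All coefficients are positive. Writing $t=t_0+\delta$ with $\delta\ge0$, we therefore have

$$\begin{aligned}P&\ge\alpha\,(1.0712+0.6514\,\ell+0.3751\,\ell^2+0.384\,\delta),\\ P_t&\ge\alpha\,(0.384+0.28\,\ell).\end{aligned}\tag{9}$$

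In (6), $B$ is uniformly distributed, and we get

$$Q=\frac{18\beta}{\ell\sqrt t}\;\mathbb E_2\frac1{D(w)},\qquad D(w)=w+\gamma\sqrt w,\qquad\gamma=h\sqrt{\ell/t}.$$

Here $w$ lies in $[\frac32-\ell,\,2-\ell]$ and has mean $\bar w=\frac53-\ell$. The representation

$$\frac1{D(w)}=\frac2\pi\int_0^\infty\frac{\gamma\,dx}{(w+x^2)(\gamma^2+x^2)}\tag{10}$$

shows that $1/D$ is convex, so

$$Q\ge\frac{18\beta}{\ell\sqrt t\,D(\bar w)}.\tag{11}$$

**Condition [B].** At $(\ell_*,t_0)$, inequalities (9) and (11) give $P>0.9039$ and $Q>0.1055$. Hence $U>1.0094$.

We now bound the slope. In the series for $\ell\,\partial_\ell P/\alpha$, the terms $j=1,2$ add up to $0.1517\ldots$. The remaining terms add up to at most

$$\frac3{2h_0}\cdot\frac4{15}\,\ell_*^2\sum_{j\ge3}j\big(\tfrac23\ell_*\big)^{j-2}<0.00754 .$$

This gives $0.113<\ell\,\partial_\ell P<0.1191$. For the second summand,

$$-\ell\,\partial_\ell Q=\mathbb E_2J(w),\qquad J=\frac{18\beta}{\ell\sqrt t}\Big[\frac1D+\ell\Big(\frac1D\Big)'+\frac{\gamma}{2\sqrt w\,(\sqrt w+\gamma)^2}\Big].$$

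The last term is log-convex. The sum of the first two is convex by (10), because $x^{-1}-\ell x^{-2}$ is convex for $x\ge3\ell$. Thus $\mathbb E_2J$ lies between

$$J(\bar w)=0.1163\ldots\quad\text{and}\quad\tfrac23J(\tfrac32-\ell_*)+\tfrac13J(2-\ell_*)<0.119 .$$

It follows that $-0.006<sU_\tau(s,t_0)<0.0028$. On the interval in [B], we have $-2.47<\tau/s-1<0.65$, and hence $\Lambda>1.002$. The right side of [B] is less than $1.001$.

**Condition [C].** For $t\ge t_0$, we have $h/\sqrt t<1.94$. Using $2\sqrt{\ell\bar w}\le x\bar w+\ell/x$ with $x=\frac17$ and with $x=0.36$, we get

$$D(\bar w)\le1.9+5.66\,\ell\qquad\text{and}\qquad D(\bar w)\le2.25+1.35\,\ell.\tag{12}$$

First let $\rho=\frac23\ell$. By (9),

$$P+2(t-\rho)P_t\ge0.921+0.192\,\ell+0.86\,\delta .$$

By (11), the first bound in (12), and the convexity of $t^{-3/2}$,

$$\frac\rho t\,Q\ge\frac{0.16}{1.9+5.66\,\ell}-0.61\,\delta .$$

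With $x=1.9+5.66\,\ell$, the sum is at least $0.856+0.0339\,x+0.16/x>1.003$.

Second let $\rho=t$. By (9), $P\ge0.8006+0.486\,\ell+0.28\,\ell^2+0.287\,\delta$. The lower bound for $Q$ given by (11) and the second bound in (12) is log-convex in $(\ell,t)$. Its tangent plane at $(0.2,t_0)$ yields $Q\ge0.2107-0.554\,\ell-0.24\,\delta$. Hence

$$P+Q\ge1.0113-0.068\,\ell+0.28\,\ell^2>1.007 .$$

This proves [C], so the value of $s$ that belongs to the 600-cell is admissible.

### 4.2 Small Facets in All Dimensions

For small $s$, we choose $t_0=\frac43s$ and rescale by $\tau=sx$ and $t=sy$. All constants implied by $O(\cdot)$ are independent of the dimension. We set

$$a=\frac n{2(n+2)},\qquad c=\frac{2(1+nr)}n=2+\frac2n-\frac2{n^2}.$$

**The model.** With $\eta$ and $B$ as in (6), define

$$\kappa=\frac nd\,(1+\|\eta\|^2),\qquad\zeta=\frac{\kappa B}{1-B+\kappa B}\in[0,1].$$

Let $\tilde{\mathbb E}$ be the expectation obtained by weighting $\mathbb E_{n-1}$ with $w^{-(n-2)/2}(1-B+\kappa B)^{-1/2}$ and normalizing, where $w$ is taken at $\tau=s$. Our models for $Q$ and $U$ are

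$$q(x,y)=x^{-\frac{n-1}2}\,\tilde{\mathbb E}\big[((1-\zeta)x+\zeta y)^{-1/2}\big],$$

$$u(x,y)=(y-1)+nr(x-1)+c\,(q(x,y)-1).$$

Both are convex. The tangent line of $u(\cdot,\frac43)$ at $x=1$ is $u_0+u_1(x-1)$, where

$$u_0=\tfrac13-K,\qquad u_1=\tfrac n2K+K'-1,$$

$$K=c\,\tilde{\mathbb E}\big[1-(1+\zeta/3)^{-1/2}\big],\qquad K'=\tfrac23c\,\tilde{\mathbb E}\big[\zeta(1+\zeta/3)^{-3/2}\big].$$

The following lemma is proved in Appendix A.

**Approximation Lemma.** *Every $s$ below an absolute constant is admissible, provided that*

$$u_0+u_1(x-1)\ge0.01\qquad\text{for }-\tfrac8{3(n-1)}\le x\le\tfrac4{3r},\tag{13}$$

$$u+(y-\varrho)(2-cq/y)\ge0.01\qquad\text{for }y\ge\tfrac43\text{ and }0<rx\le\varrho\le y.\tag{14}$$

To verify these inequalities, we need bounds on $\bar\zeta=\tilde{\mathbb E}\zeta$. We have $\kappa\ge1$, so the weight decreases both in $B$ and in $\|\eta\|^2$. By Chebyshev's integral inequality, $\tilde{\mathbb E}[B\mid\eta]\le\frac2{n+1}$ and $\tilde{\mathbb E}\kappa\le\frac{n+2}{n+1}\le\frac54$. For an upper bound, we use $\zeta\le\kappa B$. For a lower bound, we use $1\le1-B+\kappa B\le\kappa$, which gives $\tilde{\mathbb E}[\zeta\mid\eta]\ge\frac2{n+1}\kappa^{-1/2}$. Together with Jensen's inequality, this yields

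$$\frac{1.78}{n+1}\le\bar\zeta\le\frac2n .\tag{15}$$

For $n=3$, we need a little more. Integrating over $B$ gives

$$x\,q(x,y)=\tilde{\mathbb E}\big[((1-\zeta')\sqrt x+\zeta'\sqrt y)^{-1}\big],\qquad\zeta'=\frac{\sqrt\kappa}{1+\sqrt\kappa}.\tag{16}$$

Comparing derivatives at $(1,1)$ shows $\bar\zeta=\tilde{\mathbb E}\zeta'$. Since $\zeta'$ is concave and increasing in $\kappa$, we get $\bar\zeta\le0.528$ in this case.

**The tangent line.** By concavity and $(1+\zeta/3)^{3/2}\ge1+\zeta/2$,

$$\big(1-\tfrac{\sqrt3}2\big)c\,\bar\zeta\le K\le\frac{c\,\bar\zeta}6,\qquad K'\le\frac{4c\,\bar\zeta}{3(2+\bar\zeta)} .$$

We also have $K'\ge3K$. Indeed, with $\omega=\sqrt{1+\zeta/3}$, the pointwise inequality reduces to $2(\omega+1)\ge3\omega^2$, which holds since $1\le\omega^2\le\frac43$.

Now $c=\frac{22}9$ for $n=3$, and $2<c\le\frac{19}8$ for $n\ge4$. The bounds on $\bar\zeta$ therefore imply that for all $n\ge3$,

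$$u_0\ge0.118,\qquad u_1\le0.03,\qquad K'\le0.69,\qquad K\ge\frac{0.238\,c}{n+1}.$$

At the left end of the interval in (13), the line is at least $0.118-\frac73\cdot0.03>0.01$. At the right end, $x-1=\frac13+\varepsilon$ with $\varepsilon=\frac4{3(n^2-1)}$. Using $K'\ge3K$, the line is at least

$$K\Big(\frac n6+\frac{n+6}2\,\varepsilon\Big)-\varepsilon .$$

This exceeds $0.01$ for $n=3$ and $n=4$ by direct evaluation. For $n\ge5$, it does so because $nK/6>0.066$ and $\varepsilon<0.056$. This proves (13).

**The case $\varrho=y$.** Here (14) claims $u\ge0.01$. By convexity, $u$ lies above its tangent plane at $(1,\frac43)$, which is

$$u_0+u_1(x-1)+\big(1-\tfrac34K'\big)\big(y-\tfrac43\big).$$

By (13), this is at least $0.01$ on the segment $y=\frac43$, $0\le x\le\frac4{3r}$. Every other point of the region is reached from this segment by moving in the directions $(0,1)$ and $(1/r,1)$. The plane increases in the first direction because $K'\le0.69$. Its derivative in the second is at least $\frac n2K-\frac1{n^2-1}>0$.

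**The case $\varrho=rx$.** If $cq\le2y$, then (14) follows from the previous case. Otherwise $q>1$, which forces $x<1<y$. The left side of (14) is

$$H=3y+(n-2)rx+\frac{crxq}y-(1+nr+c).$$

Suppose first $n\ge4$. Jensen's inequality and (15) give $q\ge x^{-(n-1)/2}z^{-1/2}$, with $z=x+\frac2n(y-x)$. Hence $(n-2)x+\frac2ny+cxq/y$ is at least the sum of the following $n$ numbers:

- $n-3$ copies of $\big(1+\frac2{n(n-3)}\big)x$,
- one copy of $z$,
- two copies of $\frac c{2y}\,x^{-(n-3)/2}z^{-1/2}$.

Their product is at least $(1+\frac2n)\,c^2/(4y^2)$, and their sum is at least $n$ plus the logarithm of their product. Thus

$$H\ge3y-1-c-r\Big[\frac{2y}n+2\log y-2\log\frac c2-\log\Big(1+\frac2n\Big)\Big].$$

The bracket is positive, so we may replace $r$ by $1$. The resulting bound increases with $y$. At $y=\frac43$, the inequality $\log(1+\varepsilon)\ge\varepsilon-\varepsilon^2/2$ shows that it is at least $0.424-\frac2{3n}-\frac3{n^2}>0.06$.

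Suppose second $n=3$. By (16) and Jensen's inequality,

$$\frac{crxq}y\ge\frac{176}{81\,y\,(0.472\sqrt x+0.528\sqrt y)}\ge2.43-1.02\sqrt x-2\big(y-\tfrac43\big).$$

The last step uses the tangent plane at $(0.55,\frac43)$ of the middle expression, which is log-convex in $(\sqrt x,y)$. Since $1+nr+c=\frac{55}9$, we get $H\ge0.318+\frac89x-1.02\sqrt x>0.02$.

This proves (14), so every $s$ below an absolute constant is admissible.

## 5 Discussion

We have not computed the constant $s_0$, and our results leave the simplex bound open for the remaining values of $s$. Numerical verification of the three conditions would likely extend the range in any fixed dimension, but it cannot cover everything. For the four-dimensional cross-polytope, condition [A] gives $\frac{3\pi}4\alpha=\frac12-\frac2\pi<0$, so the Symmetrization Lemma no longer applies. Does the simplex bound hold whenever [A] produces two positive weights?

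The transfer in our proof crosses only ridges. Intrinsic volumes of lower order suggest transfers across faces of every dimension. In particular, does the 600-cell maximize the second intrinsic volume among inscribed polytopes with 120 vertices?

## Appendix A. Calculations

We prove the Approximation Lemma. Since $ns$ need not be small, we keep track of the factors $n$. A star indicates evaluation at $\tau=t=s$.

**The first summand.** Let $\tau,t=O(s)$, so that $p$ and $h$ are $1+O(s)$. Differentiating (5) gives

$$hP_\tau=\alpha\,\mathbb E_n\Big[\tfrac dn(1-\|\eta\|^2)\,p^{-\frac{n+1}2}\cdot\tfrac{n-1+B}2\,(1+O(sB))\Big].$$

The variable $B$ is independent of $\eta$, and $n\,\mathbb E_nB<2$. Hence

$$hP_\tau=\alpha\,\mathbb E_n\Big[\tfrac dn(1-\|\eta\|^2)\,p^{-\frac{n+1}2}\Big]\,\big(da+O(s)\big),\tag{17}$$

in which the expectation does not depend on $t$. The ratios $(p/(1-\ell))^{-(n\pm1)/2}$ lie between $1-O(sn\|\eta\|^2)$ and $1$, and $n\,\mathbb E_n\|\eta\|^2<2$. Thus (5) and (17) imply

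$$P_t=a\,(1+O(s))\,P,\qquad P_\tau=nra\,(1+O(s))\,P.\tag{18}$$

**The second summand.** We rewrite (6) as

$$hQ=\beta n^2\ell^{-n/2}\,\mathbb E_{n-1}\Big[w^{-\frac{n-2}2}\Big(1-B+B\,\frac{wt}{\ell h^2}\Big)^{-1/2}\Big].$$

At $\tau=s$ and $t=sy$ with $1\le y\le\frac43$, the inner parenthesis is $(1-B+\kappa By)(1+O(sB))$. Set $\varphi=(1-\zeta+\zeta y)^{-1/2}$. Differentiating and using $n\,\tilde{\mathbb E}B<2$, we get

$$-\frac{s\,hQ_\tau}{h_*Q^*}=\tilde{\mathbb E}\Big[\Big(\frac n2-\frac{(n-2)\ell}{2w}\Big)\varphi-\frac{\zeta y}2\,\varphi^3\Big]+O(s),\qquad\frac{sQ_t^*}{Q^*}=-\frac{\bar\zeta}2+O(s).\tag{19}$$

In particular, $s(Q^*_\tau+Q^*_t)=-\frac n2(1+O(s))\,Q^*$.

**Condition [A].** By (18) and (19), the condition consists of the two equations

$$P^*+Q^*=1,\qquad sa(1+nr)P^*=\tfrac n2(1+O(s))\,Q^* ,$$

whose coefficients do not depend on $\alpha$ and $\beta$. The solution is positive, so $\alpha,\beta>0$, and

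$$Q^*=sac\,(1+O(s)),\qquad P^*=1-Q^* .$$

If $y$ and $n|x-1|$ are bounded, then (18) and (6) now give

$$\begin{aligned}P&=P^*+sa\,[(y-1)+nr(x-1)]+O(s^2),\\ P_t&=a+O(s),\\ Q&=sac\,q(x,y)\,(1+O(s)).\end{aligned}\tag{20}$$

**Condition [B].** From (20), we have $U(s,t_0)=1+sa\,(u_0+O(s))$. To find the slope, we start at $t=s$, where [A] gives

$$U^*_\tau=-U_t^*=-a\,(1-c\bar\zeta/2)+O(s).$$

As $t$ moves from $s$ to $t_0$, the quantity $hP_\tau$ changes by $O(s)$, by (17). The quantity $hQ_\tau$ changes by $a\,(\frac n2K+K'-c\bar\zeta/2)+O(s)$, by (19). Here the term $(n-2)\ell/(2w)=O(ns)$ contributes only $O(s)$, because $\tilde{\mathbb E}(1-\varphi)=O(1/n)$ by (15). Adding up, we get $U_\tau(s,t_0)=au_1+O(s)$.

Hence $\Lambda(sx)=1+sa\,[u_0+u_1(x-1)+O(s)]$ on the interval in [B]. The right side of [B] is $1+O(s^2)$, so (13) implies [B] for small $s$.

**Condition [C].** Suppose [C] fails at $\tau=sx$, $t=sy$, $\rho=s\varrho$. Since $P_t\ge0$, we then have

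$$P+\frac{rx}y\,Q\le1.\tag{21}$$

We first show that $y$ and $\epsilon=n(1-x)$ are bounded by an absolute constant. The function $P$ is jointly convex in $(\tau,t)$, because $-h$ is convex in $t$ and so the exponent in its defining integral is convex. By (18), its tangent plane at $(s,s)$ gives

$$(P-1)/s\ge a'y-a''\epsilon-O(1),$$

with $a'$ and $a''$ between two positive absolute constants. If $\epsilon\le6$, then this and (21) bound $y$ and $|\epsilon|$.

If $\epsilon>6$, then $n>6$, and the same inequalities give $y=O(\epsilon)$ and $1-P=O(s\epsilon)$. In (6), we have $1\le w/w_*\le1+O(s\epsilon/n)$, and the inner parenthesis is at most $yw/w_*$ times its starred value. Therefore

$$\frac{rx}y\,Q\ge rQ^*y^{-3/2}x^{-\frac{n-3}2}e^{-O(s\epsilon)}\ge rQ^*y^{-3/2}e^{\epsilon/5}.$$

Now (21) implies $e^{\epsilon/5}=O(\epsilon^{5/2})$, which again bounds $\epsilon$ and $y$.

We may therefore apply (20). Writing $H$ for the left side of (14), the left side of [C] is

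$$1+sa\,\big[H+O(s)\,(1+\varrho q/y)\big].$$

Since $c\varrho q/y=H+O(1)$ and $H\ge0.01$, this exceeds $1$ once $s$ is below an absolute constant. This contradicts the assumed failure of [C] and completes the proof. ∎
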